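\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\wid}{\mathsf{width}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\PW}{\mathsf{Pathwidth}}
\newcommand{\Trees}{\mathsf{Trees}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{\bf Pathwidth, spanning trees, and optimal random embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every connected graph of pathwidth $k\ge 1$, with arbitrary
non-negative edge lengths, has a random spanning tree in which each distance is
stretched by a factor $O(k)$ in expectation. This is optimal up to the constant,
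even among trees that need not be subgraphs. It improves the bound $(4k)^{k^3+1}$
of Lee and Sidiropoulos, whose trees are not spanning trees of the given graph.
It also proves the conjecture of Borradaile, Chambers, Eppstein, Maxwell, and
Nayyeri that graphs of bounded pathwidth have spanning trees of constant stretch.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite connected graph. Each length function
$\len:E\to[0,\infty)$ turns $G$ into a \emph{metric graph}, with shortest-path
distance $d_G$. We ask how well $d_G$ can be approximated by trees, and we want
an answer that depends on the structure of $G$ but not on its size or on the
lengths.

\medskip\noindent
{\bf Flows, cuts, and trees.}
One source of this question is the theory of multi-commodity flows. The worst
ratio between the sparsest cut and the maximum concurrent flow in $G$ equals the
worst distortion needed to embed a shortest-path metric of $G$ into $L_1$
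\cite{LLR95,GNRS04}. Gupta, Newman, Rabinovich, and Sinclair \cite{GNRS04}
conjectured that this ratio is bounded on every family that excludes a minor.
Tree metrics embed isometrically into $L_1$, so approximation by random trees is
one way to obtain such a bound. It also gives more than an $L_1$ embedding does:
many problems in network design, routing, and online computation can be solved
on the tree and transferred back to the graph.

\subsection{Simplifying the topology by deleting edges}

A \emph{stochastic $D$-embedding} of $G$ into a family $\mathcal G$ is a random
metric graph $H\in\mathcal G$ with a random map $F:V\to V(H)$ that never
decreases a distance and satisfies $\E[d_H(F(x),F(y))]\le D\cdot d_G(x,y)$ for
all $x,y\in V$. As in \cite{LS13}, we write
$\mathcal F\overset{D}{\rightsquigarrow}\mathcal G$ when every metric graph in
$\mathcal F$ has such an embedding.

Every $n$-point metric embeds into random trees with $D=O(\log n)$ \cite{FRT04},
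and this cannot be improved even for graphs of treewidth two \cite{GNRS04}. Lee
and Sidiropoulos discovered that the dependence on $n$ disappears for the family
$\PW(k)$ of graphs of pathwidth at most $k$.

\begin{theorem}[\cite{LS13}]\label{thm:LS}
For every $k\geq 1$, one has
$\PW(k)\overset{D}{\rightsquigarrow}\Trees\cap\PW(k)$ with $D\le(4k)^{k^3+1}$.
\end{theorem}

They also noted that the diamond graphs force $D=\Omega(k)$. To our knowledge,
no better upper bound independent of $n$ has appeared. Embeddings into $L_1$ are
better understood. Abraham, Filtser, Gupta, and Neiman \cite{AFGN22} obtained
distortion $O(\sqrt k)$ for pathwidth $k$, and recent preprints
\cite{OAI26a,OAI26b} give bounded distortion for planar graphs and for graphs of
bounded treewidth. These results do not produce trees. For the related class of
$k$-outerplanar graphs, Chang, Conroy, Eliot, Le, and Vinayak \cite{CCELV26}
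recently obtained random trees with distortion polynomial in $k$.

The most restrictive kind of tree embedding only deletes edges, so that the
target is a \emph{spanning tree} of $G$ with the inherited lengths. The study of
such trees began with Alon, Karp, Peleg, and West \cite{AKPW95}. After a series
of improvements \cite{EEST08,ABN08,AN19}, Hajiaghayi \cite{Haj26} reached the
optimal expected stretch $O(\log n)$ for general graphs. The trees of
Theorem~\ref{thm:LS} are not of this kind, since they may use any pair ofvertices in a common bag as an edge. Borradaile, Chambers, Eppstein, Maxwell,
and Nayyeri \cite{BCEMN20} constructed spanning trees of unweighted graphs with
expected stretch $O(b^2)$ for bandwidth $b$, and with average stretch $O(c^2)$
for cutwidth $c$. They made the following conjecture.

\begin{conjecture}[\cite{BCEMN20}]\label{conj}
Graphs of bounded pathwidth embed into distributions over their spanning trees
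with bounded distortion.
\end{conjecture}

\subsection{Results and techniques}

Our main theorem proves Conjecture~\ref{conj}, with the best possible dependence
on the pathwidth.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that, for every $k\ge1$, every connected
metric graph $G=(V,E)$ of pathwidth at most $k$ has a random spanning tree $T$
with
\[
\E[d_T(x,y)]\le Ck\cdot d_G(x,y)\qquad\text{for all }x,y\in V.
\]
Moreover, for any prescribed vertex $o$, one can require that
$d_T(o,x)\le210\,d_G(o,x)$ for all $x\in V$, with probability one.
\end{theorem}

A spanning tree never decreases a distance, and its pathwidth is at most that of
$G$. Together with the known lower bound, this determines the distortion in
Theorem~\ref{thm:LS} up to a constant factor.

\begin{corollary}\label{cor:tight}
The least $D$ for which $\PW(k)\overset{D}{\rightsquigarrow}\Trees\cap\PW(k)$ is
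$\Theta(k)$. The same is true if all trees are allowed as targets, or if only
spanning trees are allowed.
\end{corollary}

Pathwidth is at most bandwidth and at most cutwidth, so the two bounds of
\cite{BCEMN20} become $O(b)$ and $O(c)$, for every pair of vertices and arbitrary
lengths. A graph that excludes a $q$-vertex forest as a minor has pathwidth at
most $q-2$ \cite{BRST91}, which gives the next statement.

\begin{corollary}
If $F$ is a forest on $q$ vertices, then every connected $F$-minor-free metric
graph has a random spanning tree of expected stretch $O(q)$.
\end{corollary}

In Section~\ref{sec:tight} we also deduce an $O(k)$-competitive oblivious routing
along spanning trees. We do not improve the $L_1$ bound of \cite{AFGN22}; by
Corollary~\ref{cor:tight}, a stochastic embedding into trees cannot do so.

\medskip\noindent
{\bf Outline of the proof.}
We start from the star decomposition of Elkin, Emek, Spielman, and Teng
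\cite{EEST08}. It splits a cluster into a central ball and a number of cones,
each joined to the ball by one edge. A split increases the radius by a factor
$1+\e$, and cuts edges at a rate that grows as $\e\to0$. Thus one cannot repeat
it over an unbounded number of scales. We run it for a few scales only, and then
start afresh inside each piece.

At each stage there is a subtree $R$ that is already committed to the output.
Let $h$ be the distance to $R$, and let $K$ bound the number of uncommitted
vertices in any bag. Say that a cluster has \emph{level} $L$ if its largest
intersection with a bag has size $K+1-L$. The proof rests on three facts.

\begin{enumerate}
\item The cost of cutting into cones is only \emph{logarithmic} in the number of
levels gained. We can therefore shrink a cluster of level $L$ to radius about
$h/L^2$ while paying a power of $\log(1+L)$ in expected stretch. The resulting
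pieces, called \emph{cells}, are joined to $R$ in a tree pattern.

\item In this tree of cells, at most two branches entering a cell are as wide as
the whole subtree at that cell. Inside each cell we commit to a nearly isometric
tree that serves these two branches. Any route to $R$ then depends on the
recursion in only a few cells, whose radii sum to a small multiple of
$h\sum_L L^{-2}$. As this series converges, distances to $R$ grow by a constant
factor that does not compound over the recursion.

\item The committed tree of a cell can be made to meet every bag that the cell
meets. So in a cell of level $L$, the parameter $K$ drops by $L$. This pays for
the cost in the first item, and the total is $O(k)$.
\end{enumerate}

Several ingredients come from earlier work. Removing a shortest path that meets
every bag is the device used in \cite{AFGN22}. Truncated exponential radii go
back to Bartal \cite{Bar96}, and we use randomly shifted Voronoi cells as in
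Miller, Peng, and Xu \cite{MPX13}. Partitioning at a scale proportional to the
distance from a subset is familiar from \cite{LN05} and is used in
\cite{CCELV26}. Protected paths (``highways'') appear in \cite{ABN08,AN19}, and
\cite{Haj26} also recurses on a protected geodesic while keeping distances to it
within a constant factor. The two-branch property is a form of the three-subtree
lemma in \cite[Section~4]{LS13}, used here as a heavy-path decomposition. What is
new is the rule that ties the size of a cell to its level, and its use with the
two-branch property to control the radius.

\subsection{Preliminaries}

\noindent
{\bf Graphs and metrics.}
A set $A\subseteq V$ is \emph{connected} if it is non-empty and $G[A]$ is
connected. We write $d_A$ for the shortest-path distance in $G[A]$. It suffices
to prove Theorem~\ref{thm:main} for positive lengths. Indeed, one can add
$\eta>0$ to every length and let $\eta\to0$ along a sequence for which the
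distributions converge, as there are finitely many spanning trees. In
Sections~\ref{sec:cones} and~\ref{sec:main} all lengths are positive.

\medskip\noindent
{\bf Pathwidth.}
A \emph{path decomposition} of $G$ is a sequence of \emph{bags}
$B_1,\ldots,B_m\subseteq V$ such that every edge lies in some bag, and the bags
containing any given vertex form a non-empty interval. The pathwidth is at most
$k$ if there is such a sequence with all $|B_i|\le k+1$. We fix one, and put
\[
\wid(A)=\max_i|A\cap B_i|\qquad(A\subseteq V).
\]
This quantity is monotone in $A$, is at most $k+1$, and vanishes only for
$A=\emptyset$. For connected $A$, choose a vertex of $A$ in the first bag that
meets $A$, and a vertex of $A$ in the last such bag. We call these the
\emph{ends} of $A$; they may coincide.

\begin{lemma}\label{lem:ends}
If $A$ is connected, and $P\subseteq A$ is connected and contains the ends of
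$A$, then $\wid(A\setminus P)\le\wid(A)-1$.
\end{lemma}

\begin{proof}
The bags that meet a connected set form an interval. Hence $P$ meets every bag
that meets $A$.
\end{proof}

\noindent
{\bf Asymptotic notation.}
We write $\alpha\lesssim\beta$ if $\alpha\le c\beta$ for a universal constant
$c$. Logarithms are natural unless a base is shown.

\section{Warm-up: Cutting a single band into cones}\label{sec:cones}

We first solve a problem with only one scale. Let $W$ be connected, let
$\emptyset\ne O\subseteq W$, and put $h(x)=d_W(x,O)$. For each
$x\in W\setminus O$, fix a \emph{parent} $p(x)\in W$, that is, a neighbor with
$h(x)=h(p(x))+\len(x,p(x))$. A \emph{band of height $r>0$} is a set
$X\subseteq W\setminus O$ on which $h$ varies by at most $r$. An \emph{exit} of
$X$ is a vertex of $X$ whose parent is not in $X$.

\begin{lemma}\label{lem:cones}
Let $X$ be a band of height $r$, and let $0<\e\le1$. There is a random partition
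of $X$ into connected sets, called \emph{cones}, with the following properties.
\begin{enumerate}
\item Each cone $A$ contains a distinguished exit $a$, its \emph{apex}, and
\begin{equation}\label{eq:slack}
d_A(x,a)\le h(x)-h(a)+\e r\qquad\text{for all }x\in A.
\end{equation}
\item For every edge $uv$ of $G[X]$, if $A_u$ and $A_v$ denote the cones of $u$
and $v$, then
\begin{equation}\label{eq:conecut}
\pr[A_u\ne A_v]\lesssim\frac{\len(u,v)}{\e^2r}\,
\E\big[\log\big(2+\wid(X)-\wid(A_u)\big)\big].
\end{equation}
\end{enumerate}
\end{lemma}

For $Y\subseteq X$ and $x,y\in Y$, define
\[
\kappa_Y(x,y)=d_Y(x,y)+h(x)-h(y).
\]
This is the least cost of a path from $x$ to $y$ in $G[Y]$, when crossing an edge
from $z$ to $z'$ costs $\len(z,z')+h(z)-h(z')$. These costs are non-negative, the
two directions of an edge together cost twice its length, and going from $p(x)$
to $x$ costs nothing.

For $x\in X$, let $\mathrm{exit}(x)$ be the first exit in the sequence
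$x,p(x),p(p(x)),\ldots$. Call $Y\subseteq X$ \emph{closed} if $p(x)\in Y$
whenever $x\in Y$ is not an exit. The components of a closed set are closed. If
$Y$ is closed and $x\in Y$, then
\begin{equation}\label{eq:ray}
\kappa_Y(\mathrm{exit}(x),x)=0\qquad\text{and}\qquad d_Y(\mathrm{exit}(x),x)\le r.
\end{equation}

Put $\sigma=\e r/3$ and $\lambda_i=2\log(i+1)$. We assign vertices to cones in
steps $i=1,2,\ldots$, keeping the set of unassigned vertices closed. In step $i$
we do the following in each component $Y$ of that set, with fresh randomness.

\begin{quote}
Let $P$ be a shortest path in $G[Y]$ between the ends of $Y$. Let $N$ be a
maximal set of vertices of $P$ whose pairwise $d_Y$-distances exceed $\sigma/2$.
Put
\[
M=\{\mathrm{exit}(z):z\in N\},\qquad f(x)=\min_{a\in M}\kappa_Y(a,x).
\]
Sample $\rho\in[0,1]$ with density proportional to $e^{-\lambda_i\rho}$, and let
\[
U=\{x\in Y:f(x)\le(1+\rho)\sigma\}.
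\]
Then sample independent uniform variables $\zeta_a\in[0,\sigma]$ for $a\in M$.
Assign each $x\in U$ to the $a\in M$ that minimizes $\kappa_U(a,x)+\zeta_a$. The
vertices assigned to $a$, if there are any, form a cone with apex $a$.
\end{quote}

\begin{proof}[Proof of Lemma~\ref{lem:cones}]
We first check that the process is well defined. We have $M\subseteq U$, and
$f(x)\le f(p(x))$ whenever $x,p(x)\in Y$. Hence $Y\setminus U$ is closed. Each
vertex of $P$ is within distance $\sigma/2$ of $N$, so \eqref{eq:ray} gives
$f\le\sigma$ on $P$. Thus $U$ contains $P$, and
$\wid(Y\setminus U)\le\wid(Y)-1$ by Lemma~\ref{lem:ends}. The process therefore
ends, and a cone $A$ created in step $i$ satisfies
\begin{equation}\label{eq:step}
i\le1+\wid(X)-\wid(A).
\end{equation}

Since costs are non-negative, a cheapest path from $M$ to a vertex $x\in U$ stays
in $U$. So $\min_{a\in M}\kappa_U(a,x)=f(x)\le2\sigma$. Ties in the assignment
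have probability zero. If $x$ is assigned to $a$, then
\begin{equation}\label{eq:winner}
\kappa_U(a,x)\le3\sigma=\e r.
\end{equation}
Moreover, every vertex on a cheapest path from $a$ to $x$ in $G[U]$ is assigned
to $a$, because a competitor that beats $a$ there would also beat it at $x$.
Hence the cone $A$ of $x$ is connected, contains $a$, and has
$\kappa_A(a,x)\le\e r$. This is \eqref{eq:slack}.

Now fix an edge $uv$ of $G[X]$ of length $\ell$. Let $I$ be the first step in
which $u$ or $v$ is assigned. Until then they lie in a common component $Y$.
They can be separated in two ways.

\medskip\noindent
\emph{Exactly one of $u,v$ is assigned in step $I$.}
Condition on the first $i-1$ steps, and suppose $I\ge i$. The density $g$ of
$\rho$ satisfies
\[
g(s)=\frac{\lambda_ie^{-\lambda_is}}{1-e^{-\lambda_i}}
=\lambda_i\,\pr[\rho\ge s]+\frac{\lambda_i}{e^{\lambda_i}-1}\qquad(0\le s\le1).
\]
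Let $s_0=\min\{f(u),f(v)\}/\sigma-1$, so that $I=i$ exactly when $\rho\ge s_0$.
Since $|f(u)-f(v)|\le2\ell$, the set $U$ can contain exactly one of $u,v$ only if
$\rho\in[s_0,s_0+2\ell/\sigma]$. This has conditional probability at most
\[
\frac{2\ell}{\sigma}\left(\lambda_i\,\pr[\rho\ge s_0]
+\frac{\lambda_i}{e^{\lambda_i}-1}\right).
\]
Take expectations and sum over $i$. The first kind of separation has probability
at most
\[
\frac{2\ell}{\sigma}\left(\E[\lambda_I]+\sum_{i\ge1}\frac{2\log(i+1)}{i^2+2i}\right)
\lesssim\frac{\ell}{\e r}\,\E[\log(I+1)].
\]
The cone $A_u$ is created in step $I$ or later. By \eqref{eq:step}, the last
expression is at most the right side of \eqref{eq:conecut}.

\medskip\noindent
\emph{Both are assigned in step $I$, to different apexes.}
Condition on $I$ and on everything up to the choice of $U$ in that step, with
$u,v\in U$. Call $a\in M$ a \emph{candidate} if $\kappa_U(a,u)\le\e r$. By
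\eqref{eq:winner}, $u$ is assigned to a candidate. If $a=\mathrm{exit}(z)$ is a
candidate, with $z\in N$, then
\[
d_Y(z,u)\le d_Y(z,a)+d_U(a,u)\le r+(r+\e r)\le3r.
\]
As $P$ is a shortest path in $G[Y]$, all such $z$ lie on a subpath of length at
most $6r$. So there are at most $1+12r/\sigma\le37/\e$ candidates.

Fix a candidate $a$, and let
$m_a=\min_{a'\in M\setminus\{a\}}(\kappa_U(a',u)+\zeta_{a'})$. If $u$ is assigned
to $a$ and $v$ is not, then crossing the edge $uv$ once in each direction shows
that
\[
\kappa_U(a,u)+\zeta_a\le m_a\le\kappa_U(a,u)+\zeta_a+2\ell.
\]
Since $m_a$ is independent of $\zeta_a$, this has probability at most
$2\ell/\sigma$. Summing over the candidates bounds the probability of the second
kind of separation by $222\,\ell/(\e^2r)$. The logarithm in \eqref{eq:conecut} is
at least $\log2$, so the proof is complete.
\end{proof}

\section{Embedding pathwidth-$k$ graphs into spanning trees}\label{sec:main}

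Let $W$ be connected. A subtree $R$ of $G[W]$ is \emph{tight in $W$} if
$d_R(x,y)\le15\,d_W(x,y)$ for all $x,y\in V(R)$. Tight trees are the objects that
we commit to, and they can be made to pass through any five vertices.

\begin{lemma}\label{lem:five}
Any five vertices of a connected set $W$ lie on a subtree that is tight in $W$.
\end{lemma}

\begin{proof}
Start with the first vertex, and join each further vertex to the current tree $Z$
by a shortest path $Q$ in $G[W]$ from that vertex to $V(Z)$. Suppose that
$d_Z\le\alpha\,d_W$ on $V(Z)$, and that $Q$ ends at $z_0$. For $q\in V(Q)$ and
$z\in V(Z)$ we have $d_Q(q,z_0)\le d_W(q,z)$, and hence
$d_W(z_0,z)\le2d_W(q,z)$. So $d_{Z\cup Q}(q,z)\le(1+2\alpha)\,d_W(q,z)$, while
distances within $Q$ are exact. The successive values of $\alpha$ are
$0,1,3,7,15$.
\end{proof}

We prove the following statement by induction on $K$.

\begin{theorem}\label{thm:induct}
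There is a universal constant $C'$ with the following property. Let $R$ be tight
in a connected set $W$, let $K\ge0$ be an integer with
$\wid(W\setminus V(R))\le K$, and put $h(x)=d_W(x,V(R))$. Then $G[W]$ has a
random spanning tree $T\supseteq R$ such that
\begin{enumerate}
\item[(a)] with probability one, $d_T(x,V(R))\le210\,h(x)$ for all $x\in W$;
\item[(b)] $\E[d_T(u,v)]\le(C'K+15)\,\len(u,v)$ for every edge $uv$ of $G[W]$.
\end{enumerate}
\end{theorem}

We will use (a) in the following form.

\begin{lemma}\label{lem:pairs}
If $R$ is tight in $W$ and a spanning tree $T\supseteq R$ of $G[W]$ satisfies the
inequality in (a), then for all $x,y\in W$,
\[
d_T(x,y)\le3360\,\big(h(x)+h(y)\big)+15\,d_W(x,y).
\]
\end{lemma}

\begin{proof}
Let $\bar x,\bar y$ be the vertices of $R$ closest to $x,y$ in $T$, and put
$\beta=d_T(x,\bar x)+d_T(y,\bar y)$. Then $\beta\le210(h(x)+h(y))$, and
$d_T(x,y)\le\beta+15\,d_W(\bar x,\bar y)\le16\beta+15\,d_W(x,y)$.
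\end{proof}

If $K=0$, then $W=V(R)$ and we take $T=R$. From now on $K\ge1$, and
Theorem~\ref{thm:induct} is assumed for smaller values.

\medskip\noindent
{\bf Clusters and cells.}
We build a hierarchy of \emph{clusters} in $W\setminus V(R)$. A cluster is a
connected set $A$ with a \emph{root} $a\in A$, a \emph{scale} $s>0$, and a
\emph{depth} $t\ge0$. Its \emph{level} is
\[
L(A)=K+1-\wid(A)\in\{1,\ldots,K\}.
\]
Put $\e_t=1/(5(t+1)^2)$, so that $\sum_{t\ge0}\e_t<1/3$. Define $r_0(s)=2s$ and
$r_{t+1}(s)=(\frac12+\e_t)\,r_t(s)$. Since $e^{2/3}<2$,
\begin{equation}\label{eq:rt}
2^{1-t}s\le r_t(s)\le2^{2-t}s.
\end{equation}
Every cluster of scale $s$ and depth $t$ will satisfy
\begin{equation}\label{eq:radius}
d_A(x,a)\le r_t(s)\qquad\text{for all }x\in A.
\end{equation}

\begin{quote}
\emph{Depth zero.} Choose $\gamma\in[0,1)$ uniformly. For each $s=2^{j+\gamma}$
with $j\in\mathbb Z$, the \emph{shell} $\{x\in W:s\le h(x)<2s\}$ is a band of
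height $s$ for $O=V(R)$. Apply Lemma~\ref{lem:cones} to each non-empty shell,
with $\e=1$. The cones, rooted at their apexes, are the clusters of depth $0$ and
scale $s$.

\emph{Stopping.} A cluster $A$ of depth $t$ is a \emph{cell} if
$2^t\ge256\,L(A)^2$. Cells are not split.

\emph{Splitting.} Let $A$ be any other cluster, with root $a$, scale $s$, and
depth $t$. Write $r=r_t(s)$, and choose $\theta\in[r/2,\,r/2+\e_tr]$ uniformly.
The \emph{central ball} is $A^\circ=\{x\in A:d_A(x,a)\le\theta\}$, with root $a$.
The set $A\setminus A^\circ$ is a band of height $r$ in $A$, for $O=\{a\}$. Apply
Lemma~\ref{lem:cones} to it with $\e=\e_t$. The central ball and the cones,
rooted at their apexes, are clusters of scale $s$ and depth $t+1$.

\emph{Portals.} Whenever a cone is created, the edge from its apex to the parent
of that apex is declared a \emph{portal}. Here the parent is the one used in that
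application of Lemma~\ref{lem:cones}.
\end{quote}

All random choices use fresh randomness. Levels are at most $K$, so the process
stops, and the cells partition $W\setminus V(R)$. The portal of a cone of depth
zero leads to a shell of smaller scale or to $R$. The portal of any other cone
leads to the central ball of the same split.

Let us verify \eqref{eq:radius}. At depth zero it follows from \eqref{eq:slack}.
In a split, distances to $a$ are the same in $A^\circ$ as in $A$, and they are at
most $\theta\le r_{t+1}(s)$. For a cone $A'$ with apex $a'$, and $x\in A'$,
\eqref{eq:slack} gives
\begin{equation}\label{eq:detour}
d_{A'}(x,a')\le d_A(x,a)-d_A(a',a)+\e_tr\le r/2+\e_tr=r_{t+1}(s).
\end{equation}
In particular, \eqref{eq:rt} and the stopping rule show that every cell $A$ of
scale $s$ and root $a$ has
\begin{equation}\label{eq:cell}
d_A(x,a)\le\frac{s}{64\,L(A)^2}\qquad\text{for all }x\in A.
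\end{equation}

A root is passed on to the central ball at each split. So the root of every cell
is the apex of exactly one cone, and every apex is the root of a cell. Thus each
cell owns exactly one portal, which starts at its root. The \emph{route} of $x$
is the following walk: take a shortest path inside the current cell to its root,
cross the portal of that cell, and repeat until a vertex of $R$ is reached.

\begin{lemma}\label{lem:route}
Let $x\in W\setminus V(R)$.
\begin{enumerate}
\item If $x$ lies in a cluster $A$ of scale $s$ and depth $t$, then its route
stays in $A$ until it reaches the root of $A$. This part has length at most
$2r_t(s)$.
\item The route of $x$ reaches $R$, has length at most $7h(x)$, and visits only
cells of scale at most $h(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s$ and put $\delta_t=2^{2-t}s\sum_{j\ge t}\e_j$. By \eqref{eq:rt}, we have
$\e_tr_t(s)+2\delta_{t+1}\le\delta_t\le r_t(s)$. We show, from the cells upward,
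that the route reaches the root $a$ inside $A$ after length at most
\begin{equation}\label{eq:route}
d_A(x,a)+\delta_t.
\end{equation}
This is clear if $A$ is a cell, and follows directly from the inductive
hypothesis if $x\in A^\circ$. Otherwise $x$ lies in a cone $A'$ with apex $a'$.
The route goes to $a'$ inside $A'$, crosses to $p(a')\in A^\circ$, and goes to
$a$ inside $A^\circ$. Its length is at most
\[
d_{A'}(x,a')+\len(a',p(a'))+d_{A^\circ}(p(a'),a)+2\delta_{t+1}.
\]
The two middle terms sum to $d_A(a',a)$. By \eqref{eq:detour}, the total is at
most $d_A(x,a)+\e_tr_t(s)+2\delta_{t+1}$. This proves \eqref{eq:route}, and with
\eqref{eq:radius} the first claim.

Suppose the route enters a cluster of depth zero and scale $s$ at $y$, and leaves
it through its portal, arriving at $y'$. By \eqref{eq:slack} and
\eqref{eq:route}, this part has length at most
$h(y)-h(y')+s+\delta_0\le h(y)-h(y')+3s$. The first such scale is at most $h(x)$,
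and each later one is at most half of the previous one. Summing gives the second
claim.
\end{proof}

\medskip\noindent
{\bf The tree of cells.}
By Lemma~\ref{lem:route}, the portals join the cells and $R$ into a tree rooted
at $R$. Call a cell $B$ a \emph{child} of a cell $A$ if the portal of $B$ ends in
$A$, and call this endpoint the \emph{entry} of $B$. Let $\widehat A$ be the
union of $A$ and all of its descendants in this tree. It is a connected subset of
$W\setminus V(R)$. A child $B$ of $A$ is \emph{heavy} if
$\wid(\widehat B)=\wid(\widehat A)$, and \emph{light} otherwise.

\begin{lemma}\label{lem:heavy}
Every cell has at most two heavy children.
\end{lemma}

\begin{proof}
Let $B$ be a child of $A$ such that $\widehat B$ contains neither end of
$\widehat A$. The set $\widehat A\setminus\widehat B$ is connected and contains
both ends. By Lemma~\ref{lem:ends}, $\wid(\widehat B)<\wid(\widehat A)$. The sets
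$\widehat B$ for different children are disjoint, so at most two of them contain
an end.
\end{proof}

We can now finish the construction.

\begin{quote}
For each cell $A$, use Lemma~\ref{lem:five} to choose a subtree $R_A$ that is
tight in $A$ and contains the root of $A$, the ends of $A$, and the entries of
the heavy children of $A$. By Lemma~\ref{lem:ends},
\[
\wid(A\setminus V(R_A))\le\wid(A)-1=K-L(A)<K.
\]
Apply Theorem~\ref{thm:induct} to $A$ and $R_A$, with parameter $K-L(A)$ and
fresh randomness, to obtain a spanning tree $T_A$ of $G[A]$. Let $T$ be the union
of $R$, the trees $T_A$, and the portals.
\end{quote}

Then $T$ is a spanning tree of $G[W]$ that contains $R$. For a cell $A$ with root
$a$, write $h_A(y)=d_A(y,V(R_A))$. Since $a\in V(R_A)$, Lemma~\ref{lem:pairs}
applied to $T_A$ gives, for every $y\in A$,
\begin{equation}\label{eq:incell}
d_T(y,a)\le3360\,h_A(y)+15\,d_A(y,a)\le3375\,d_A(y,a).
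\end{equation}

The next two lemmas establish the radius bound and the cost of one stage.

\begin{lemma}\label{lem:a}
With probability one, $d_T(x,V(R))\le210\,h(x)$ for every $x\in W$.
\end{lemma}

\begin{proof}
Assume $x\notin V(R)$. Let $A_0,\ldots,A_n$ be the cells on the route of $x$, in
order. Put $x_0=x$, and for $i\ge1$ let $x_i\in A_i$ be the entry of $A_{i-1}$.
By the first inequality in \eqref{eq:incell} and Lemma~\ref{lem:route},
\begin{equation}\label{eq:sum}
d_T(x,V(R))\le15\cdot7h(x)+3360\sum_{i=0}^nh_{A_i}(x_i).
\end{equation}
If $A_{i-1}$ is a heavy child of $A_i$, then $x_i\in V(R_{A_i})$ and the $i$th
term vanishes. Let $0=i_0<i_1<\cdots<i_q$ be the remaining indices. The numbers
$\wid(\widehat A_i)$ are non-decreasing in $i$, are at most $K$, and increase
strictly at each of $i_1,\ldots,i_q$. Therefore
\[
\wid(A_{i_j})\le\wid(\widehat A_{i_j})\le K-(q-j),
\qquad\text{that is,}\qquad L(A_{i_j})\ge q-j+1.
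\]
All of these cells have scale at most $h(x)$. By \eqref{eq:cell},
\[
\sum_{i=0}^nh_{A_i}(x_i)\le\frac{h(x)}{64}\sum_{j=0}^q\frac1{(q-j+1)^2}
\le\frac{h(x)}{32}.
\]
So the right side of \eqref{eq:sum} is at most $105\,h(x)+105\,h(x)$.
\end{proof}

\begin{lemma}\label{lem:stage}
Let $uv$ be an edge of $G[W]$ of length $\ell<\min\{h(u),h(v)\}$. Let $L_u$ be
the level of the cell containing $u$, and let $\mathcal S$ be the event that $u$
and $v$ lie in different cells. Then
\[
\E\big[d_T(u,v)\,\1_{\mathcal S}\big]\lesssim\ell\cdot\E\big[\log^6(1+L_u)\big]
\lesssim\ell\cdot\E[L_u].
\]
\end{lemma}

\begin{proof}
Every cluster containing $u$ has level at most $L_u$. Hence, whenever we apply
Lemma~\ref{lem:cones} to a band containing $u$ and $v$, the logarithm in
\eqref{eq:conecut} is at most $\log(1+L_u)$. We divide $\mathcal S$ according to
the moment of separation.

Let $\mathcal S_*$ be the event that $u$ and $v$ lie in different clusters of
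depth zero. The numbers $h(u)$ and $h(v)$ differ by at most $\ell$, and are
within a factor two of each other. The two vertices lie in different shells with
probability at most $|\log_2h(u)-\log_2h(v)|\lesssim\ell/h(u)$. If they lie in
the same shell, its scale exceeds $h(u)/2$. So \eqref{eq:conecut} gives
\[
\pr[\mathcal S_*]\lesssim\frac{\ell}{h(u)}\,\E[\log(1+L_u)].
\]
By Lemmas~\ref{lem:a} and~\ref{lem:pairs}, we always have
$d_T(u,v)\lesssim h(u)$. Thus
\begin{equation}\label{eq:first}
\E\big[d_T(u,v)\,\1_{\mathcal S_*}\big]\lesssim\ell\cdot\E[\log(1+L_u)].
\end{equation}

For $t\ge0$, let $\mathcal S_t$ be the event that $u$ and $v$ lie in a common
cluster of depth $t$ and are separated when it is split. Let $t_u$ be the depth
of the cell of $u$. Let $\mathcal F_t$ denote the history up to the creation of
the clusters of depth $t$. Suppose that, in this history, $u$ and $v$ lie in a
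common cluster of depth $t$ and scale $s$ that is not a cell; in particular
$t<t_u$. Write $r=r_t(s)$. The central ball separates $u$ from $v$ with
probability at most $\ell/(\e_tr)$. Adding \eqref{eq:conecut}, we get
\[
\pr[\mathcal S_t\mid\mathcal F_t]\lesssim
(t+1)^4\,\frac{\ell}{r}\,\E[\log(1+L_u)\mid\mathcal F_t].
\]
By the first part of Lemma~\ref{lem:route} and \eqref{eq:incell}, both $u$ and
$v$ are within $T$-distance $3375\cdot2r$ of the root of this cluster, whatever
the later random choices are. Therefore
\begin{equation}\label{eq:later}
\E\big[d_T(u,v)\,\1_{\mathcal S_t}\big]\lesssim
\ell\cdot\E\big[(t+1)^4\,\1_{\{t<t_u\}}\log(1+L_u)\big].
\end{equation}

The cluster of depth $t_u-1$ containing $u$ was not a cell, so
$2^{t_u-1}<256\,L_u^2$. Hence $t_u\lesssim\log(1+L_u)$. Summing \eqref{eq:later}
over $t$ and adding \eqref{eq:first} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:induct}]
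Part (a) is Lemma~\ref{lem:a}. Let $c$ be a universal constant for which
Lemma~\ref{lem:stage} reads $\E[d_T(u,v)\1_{\mathcal S}]\le c\,\ell\,\E[L_u]$.
That lemma uses only part (a) of the inductive hypothesis, so $c$ does not depend
on $C'$. Take $C'=\max\{c,\,3\cdot3360\}$.

Let $uv$ be an edge of $G[W]$ of length $\ell$. If $\min\{h(u),h(v)\}\le\ell$,
then $h(u)+h(v)\le3\ell$, and Lemma~\ref{lem:pairs} gives
$d_T(u,v)\le(C'+15)\ell\le(C'K+15)\ell$.

Otherwise Lemma~\ref{lem:stage} applies. Condition on the cells and portals. If
$u$ and $v$ lie in the same cell, the inductive hypothesis bounds the conditional
expectation of $d_T(u,v)$ by $(C'(K-L_u)+15)\ell$. This quantity is non-negative
for every outcome, so
\[
\E[d_T(u,v)]\le c\,\ell\,\E[L_u]+\big(C'(K-\E[L_u])+15\big)\ell
\le(C'K+15)\,\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:induct} with $W=V$, with $R$ the single vertex $o$, and
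with $K=k+1$. Part (a) is the bound on distances to $o$. Summing part (b) along a
shortest path from $x$ to $y$ gives
$\E[d_T(x,y)]\le(C'(k+1)+15)\,d_G(x,y)\le(2C'+15)k\,d_G(x,y)$.
\end{proof}

\section{Optimality, and spanning trees for capacities}\label{sec:tight}

For completeness, we recall the lower bound noted in \cite{LS13}. The diamond
graph $\Diamond_0$ is a single edge between two terminals $s,t$. The graph
$\Diamond_{j+1}$ is obtained from a four-cycle $s,a,t,b$ by replacing each edge
with a copy of $\Diamond_j$, and has terminals $s,t$. All edges have unit length.

\begin{theorem}[\cite{GNRS04}]\label{thm:diamond}
Every stochastic $D$-embedding of $\Diamond_j$ into trees has $D\gtrsim j$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The upper bounds follow from Theorem~\ref{thm:main}. For the lower bounds, we
claim that $\Diamond_j$ with its terminals removed has a path decomposition with
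bags of size at most $j$. For $j=0$, use one empty bag. For $\Diamond_{j+1}$,
concatenate the decompositions of the four copies, adding $a$ to the bags of the
two copies that meet $a$, and $b$ to the bags of the other two. This proves the
claim. Adding $s$ and $t$ to every bag shows that $\Diamond_j\in\PW(j+1)$. Now
apply Theorem~\ref{thm:diamond} with $j=k-1$.
\end{proof}

Finally, we return to flows. Given capacities $\capa:E\to(0,\infty)$ and a
spanning tree $T$, let $\load_T(f)$ be the total capacity of the edges $uv$ whose
path in $T$ uses the edge $f$. The next statement follows from
Theorem~\ref{thm:main} by the duality of R\"acke \cite{Rac08} and of Andersen and
Feige \cite{AF09}.

\begin{corollary}
Every connected capacitated graph of pathwidth at most $k$ has a random spanning
tree $T$ with $\E[\load_T(f)]\le Ck\cdot\capa(f)$ for every edge $f$. Splitting
each demand among its tree paths according to this distribution is an oblivious
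routing with competitive ratio at most $Ck$.
\end{corollary}

\begin{proof}
Let $\pi$ be a probability vector on $E$, and set $\len(f)=\pi(f)/\capa(f)$. For
every spanning tree $T$,
\[
\sum_{f\in E}\pi(f)\,\frac{\load_T(f)}{\capa(f)}
=\sum_{uv\in E}\capa(u,v)\,d_T(u,v).
\]
By Theorem~\ref{thm:main}, some $T$ makes the right side at most
$Ck\sum_{f}\capa(f)\len(f)=Ck$. The minimax theorem gives the first claim.

For $f\in E(T)$, the number $\load_T(f)$ is the capacity of the cut between the
two components of $T-f$. So a set of demands that can be routed in $G$ within the
capacities sends at most $\load_T(f)$ across $f$ when it is routed in $T$. Taking
expectations gives the second claim.
\end{proof}

\end{document}
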